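\documentclass[12pt,oneside]{amsart}
\usepackage{amssymb, amsmath, amsthm}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem*{theorem-Main}{Theorem \ref{Thm: Unknotting}}
\newtheorem*{theorem-Band}{Theorem \ref{Thm: Band}}

\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\R}{\mathbb R}
\newcommand{\nil}{\varnothing}
\newcommand{\defn}[1]{\textbf{#1}}
\newcommand{\bd}{\partial}

\begin{document}

\title{Taut Foliations and Knots with Unknotting Number One}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
A knot is persistently foliar if every non-meridional slope is realized by a co-oriented taut foliation of its exterior. We prove that every knot with unknotting number one and genus at least two is persistently foliar. Consequently, all non-trivial surgeries on such a knot carry taut foliations, and knots with unknotting number one satisfy the cabling conjecture. We deduce this from a theorem about knots obtained by attaching a band to a non-split link. The proof uses the idea behind Taylor's band taut hierarchies to confine the failure of tautness after a 2--handle addition to a single solid torus, and then refoliates that solid torus.
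\end{abstract}

\maketitle

\section{Introduction}

Gabai \cite{G3} proved Property R by constructing a taut foliation of the exterior of a non-trivial knot that meets the boundary in longitudes. Li and Roberts \cite{LR} showed that all slopes sufficiently close to the longitude can be realized as well. Following Delman and Roberts \cite{DR2}, a knot $K \subset S^3$ is \defn{persistently foliar} if, for every slope other than the meridian, its exterior has a co-oriented taut foliation meeting the boundary transversally in parallel curves of that slope. They conjecture that a knot is persistently foliar unless it has a non-trivial reducible or L-space surgery. This is a version, for knots, of the L-space conjecture \cite{BGW, J}.

Many knots are known to be persistently foliar. Examples include hyperbolic fibered knots with fractional Dehn twist coefficient zero \cite{R}, sums of fibered knots \cite{DR2}, and knots with suitable Seifert surfaces or diagrams \cite{DR1, SZ}. These constructions begin with a fibration or with an explicit piece of the knot. Our main result requires neither.

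\begin{theorem-Main}
Suppose that some crossing change lowers the genus of a knot $K \subset S^3$ by at least two. Then $K$ is persistently foliar. In particular, every knot with unknotting number one and genus at least two is persistently foliar.
\end{theorem-Main}

The number two cannot be lowered: the trefoil has unknotting number one, and it has both reducible and L-space surgeries. The genus one knots with unknotting number one are the doubled knots \cite{K, ST}. Our method says nothing about them; see \cite{DR1, Sa} for foliations on their surgeries.

Theorem \ref{Thm: Unknotting} has the following consequences (Corollaries \ref{Cor: Surgeries} and \ref{Cor: Cabling}):
\begin{itemize}
\item Every non-trivial surgery on a knot with unknotting number one and genus at least two has a co-oriented taut foliation. The homology spheres among these surgeries have left-orderable fundamental groups.
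\item The cabling conjecture \cite{GS} holds for all knots with unknotting number one. The trefoils are the only such knots with a reducible surgery.
\end{itemize}
As far as we know, neither statement was previously known.

Two earlier results are especially close. Scharlemann and Thompson \cite{ST} and Kobayashi \cite{K} showed that a knot with unknotting number one has a minimal genus Seifert surface with a Hopf band plumbed on. Delman and Roberts \cite{DR1} showed that a knot is persistently foliar if a minimal genus Seifert surface has a plumbed unknotted band with at least \emph{two} full twists. A Hopf band is not enough by itself, as torus knots show. We use instead the fact that a crossing change is a band move, and prove the following. For an oriented link $L$, let $\chi(L)$ be the largest Euler characteristic of a Seifert surface for $L$ without closed components.

\begin{theorem-Band}
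Suppose that a knot $K \subset S^3$ is obtained from a non-split oriented two-component link $L$ by attaching a band compatibly with the orientations. If $\chi(K) < \chi(L) - 1$, then $K$ is persistently foliar.
\end{theorem-Band}

This should be compared with Taylor's theorem \cite{T1, T2} that band sums of split links satisfy the cabling conjecture. The method he introduced there is the starting point of this paper.

\section{Motivation and Outline}

Let $\beta$ be the core of the band, viewed as an arc in the exterior of $L$. The inequality in Theorem \ref{Thm: Band} says that $\beta$ cannot be moved off any Seifert surface realizing $\chi(L)$. A surface that is best possible in the complement of $\beta$ therefore ceases to be taut when $\beta$ is filled in. We would like to know where tautness is lost.

For a knot in place of an arc, Gabai \cite{G2} answers this by building a sutured manifold hierarchy that avoids the knot. For an arc, the usual hierarchies cut the arc into many pieces, and several of them may share the responsibility. Taylor's idea \cite{T1} is to carry a disc containing the arc through the hierarchy. He arranges for each decomposing surface to cross the top of the disc with a single sign, and likewise the bottom. All but one of the pieces of the disc are then product discs or cancelling discs, and tautness is lost in one final piece, pierced once by the arc. He counts intersections with the sutures of this piece to obtain an inequality for essential surfaces.

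We keep the final piece and use it to build a foliation. After $\beta$ is removed, the piece is a solid torus with four longitudinal sutures, one of which is a meridian of $\beta$. The rest of the exterior $N$ of $L \cup \beta$ can be foliated, with two once-punctured tori in $\bd N$ as leaves. The remaining part of the exterior of $K$ is a compressionbody that can be foliated with any non-meridional boundary slope. The obstacle to combining the two foliations is that both have a convex corner along the meridian of $\beta$. The two extra sutures of the solid torus leave exactly enough room to turn the leaves around this corner.

We need more control than the statements in \cite{T1} provide, so we construct the hierarchy directly. We close the arc up to a knot $C$, and the disc becomes an annulus $Q$. Section \ref{Sec: SM} records the sutured manifold theory we quote. Sections \ref{Sec: Decomp} and \ref{Sec: Hierarchies} construct the hierarchy, and Section \ref{Sec: Foliations} converts it into a foliation. Section \ref{Sec: Bands} turns the corner and proves Theorem \ref{Thm: Band}. Section \ref{Sec: Unknotting} gives the applications.

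\section{Sutured Manifolds}\label{Sec: SM}

\subsection{Background}
We use Scharlemann's form \cite{S1} of Gabai's theory \cite{G1}, with empty 1--complex. We write $\eta(\cdot)$ for a regular neighborhood.

A sutured manifold $(W,\gamma)$ has annuli $A(\gamma) \subset \bd W$ with oriented cores $\gamma$, and a union of tori $T(\gamma) \subset \bd W$. The rest of the boundary is $R(\gamma) = R_+ \cup R_-$, where $R_+$ is co-oriented outward and $R_-$ inward. A surface $S$ is \defn{taut} if it is incompressible and minimizes the Thurston norm in its class in $H_2(W,\bd S)$. The sutured manifold is \defn{taut} if $W$ is irreducible and $R_+$, $R_-$ and $T(\gamma)$ are taut.

All of our decomposing surfaces $S$ are disjoint from $T(\gamma)$. Decomposing along $S$ adds one copy of $S$ to $R_+$ and one to $R_-$. The new sutures are the oriented double curve sum of $\gamma$ and $\bd S$. A \defn{product disc} is a properly embedded disc meeting $\gamma$ transversally twice. It is \defn{essential} if its boundary is essential in $\bd W$. The surface $S$ is \defn{conditioned} if:
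\begin{enumerate}
\item[(C1)] $\bd S$ meets each annulus of $A(\gamma)$ either in circles oriented like $\gamma$ or in coherently oriented spanning arcs;
\item[(C2)] no non-empty collection of closed components of $\bd S \cap R(\gamma)$ is trivial in $H_1(R(\gamma),\bd R(\gamma))$.
\end{enumerate}

\begin{theorem}[Scharlemann]\label{Thm: Sch}
Let $(W,\gamma)$ be a sutured manifold and let $T = T(\gamma)$.
\begin{enumerate}
\item The result of decomposing $(W,\gamma)$ along a product disc is taut if and only if $(W,\gamma)$ is taut.

\item Suppose that $(W,\gamma)$ is taut and that $y \in H_2(W,\bd W - T)$ is non-zero. Let $\Gamma \subset R(\gamma)$ be a properly embedded oriented 1--manifold representing the image of $y$ in $H_1(R(\gamma),\bd R(\gamma))$. Assume that $\Gamma$ satisfies (C2) and that its endpoints on each component of $\bd R(\gamma)$ have a single sign. Then there is a surface $S$ representing $y$, with $S \cap T = \nil$ and $\bd S \cap R(\gamma) = \Gamma$, that has the following property. For large $k$, the double curve sum of $S$ with $k$ copies of $R(\gamma)$, with closed separating components discarded, is taut and conditioned and gives a taut decomposition.

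\item There is no infinite sequence of connected taut sutured manifolds in which each is a component of the result of a taut decomposition of its predecessor along one of the following: an essential product disc or, if there is no such disc, a homologically non-trivial conditioned surface without closed components.

\item Suppose that each component of $W$ meets $\gamma$. If a sequence of decompositions along product discs and conditioned surfaces without closed components leads from $(W,\gamma)$ to a taut sutured manifold, then $(W,\gamma)$ is taut.
\end{enumerate}
\end{theorem}

Part (1) is \cite[Lemma 4.2]{S1}, part (2) is \cite[Theorems 2.5 and 2.6]{S1}, and part (4) is \cite[Corollary 3.9]{S1}. Part (3) is the decrease in complexity by which \cite[Theorem 4.19]{S1} is proved; it is used in the same way in \cite[Section 7]{T1}. We also use the standard fact that a Seifert surface $S$ for a non-split link $L$ has $\chi(S) = \chi(L)$ if its complementary sutured manifold is taut \cite{G1}.

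\begin{theorem}[{Gabai \cite[Theorem 4.2]{G1}}]\label{Thm: Gabai}
Suppose that $(M,\gamma)$ is connected and taut, with $\gamma \neq \nil$ and $T(\gamma) = \nil$. Then $M$ has a co-oriented foliation, tangent to $R(\gamma)$ and transverse to $A(\gamma)$, with no Reeb annuli in $A(\gamma)$. Each interior leaf meets a closed transversal or a transverse arc with its endpoints in $R(\gamma)$.
\end{theorem}

\subsection{Marked sutured manifolds}
A \defn{marked sutured manifold} $(M,\gamma,q)$ consists of the following:
\begin{enumerate}
\item[(M1)] a connected sutured manifold $M \subset S^3$ with $\bd M$ connected, $\gamma \neq \nil$ and $T(\gamma) = \nil$;
\item[(M2)] a simple closed curve $q \subset \bd M$ meeting $A(\gamma)$ in exactly two spanning arcs.
\end{enumerate}
The arcs $q \cap R_+$ and $q \cap R_-$ are the \defn{top} and \defn{bottom} of $q$. Push $q$ into the interior of $M$ to obtain a knot $C$, and let $Q$ be the annulus swept out. The pair $(C,Q)$ is determined up to isotopy by $q$. We also require:
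\begin{enumerate}
\item[(M3)] $C$ is unknotted in $S^3$, and $Q$ gives its zero framing $\lambda$.
\end{enumerate}
Let $W = M - \mathring\eta(C)$, with $T = \bd\eta(C)$ as a toral suture. We use $Q$ also for the annulus $Q \cap W$. The marked sutured manifold is \defn{$Q$--taut} if $(W,\gamma)$ is taut. Let $W(\lambda)$ be the Dehn filling of $W$ along $\lambda$. By (M3), it embeds in $S^1 \times S^2$.

We say that $q$ \defn{splits} if there are a product disc $P \subset W$ and an annulus in $W$ from $\lambda$ to a curve $e \subset R(\gamma) - \bd P$, such that $q$ is the band sum of $\bd P$ and $e$ along an arc in $R(\gamma)$.

\begin{lemma}\label{Lem: Parallel}
Suppose that $(M,\gamma)$ satisfies (M1), that $C \subset M$ is a knot, and that $W = M - \mathring\eta(C)$ is taut. If an annulus $A \subset W$ joins a longitude of $C$ to a curve in $R(\gamma)$, then $(M,\gamma)$ is taut.
\end{lemma}

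\begin{proof}
Say that $A$ meets $R_+$. The manifold $W^-$ obtained from $W$ by removing $\eta(T \cup A)$ is homeomorphic to $M$ as a sutured manifold. It is irreducible, since a ball in the interior of $W$ whose boundary misses $T \cup A$ is disjoint from $T \cup A$. The surface $R_-$ is taut in $W$, and so also in $W^-$.

The surface $R_+(W^-)$ is homeomorphic to $R_+(W)$, and their classes in $W$ differ by $\pm[T]$. A surface of smaller norm in the class of $R_+(W^-)$, together with a copy of $T$, would contradict the tautness of $R_+(W)$. So $R_+(W^-)$ is norm minimizing. It has no closed components, so any compressible component is an annulus. The boundary of that annulus would be null-homotopic in $W$, and the corresponding annulus of $R_+(W)$ would be compressible.
\end{proof}

\section{Decompositions}\label{Sec: Decomp}

Let $(M,\gamma,q)$ be $Q$--taut. Let $S \subset W$ be a product disc or a conditioned surface without closed components, and suppose that decomposing $W$ along $S$ is taut. We say that $S$ \defn{respects} $Q$ if it meets $Q$ only in arcs and if every piece into which it cuts $Q$ meets the new sutures exactly twice. One of these pieces is an annulus $Q'$ adjacent to $T$, and the others are product discs.

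In this case, decompose $M$ along $S$ and then along all of these product discs. Let $M'$ be the component containing $C$, and let $q'$ be the outer boundary of $Q'$. We call
\[
(M,\gamma,q) \stackrel{S}{\to} (M',\gamma',q')
\]
a \defn{marked decomposition}, and we say that the other components are \defn{set aside}. By Theorem \ref{Thm: Sch}(1), those components and $M' - \mathring\eta(C)$ are taut. We check below that all components satisfy (M1), so that $(M',\gamma',q')$ is again a $Q$--taut marked sutured manifold.

\subsection{Treads}
Suppose that $S$ is conditioned. Shrink $A(\gamma)$ to a thin neighborhood of $\gamma$, so that the circles of $\bd S$ that lay in $A(\gamma)$ now lie in $R(\gamma)$. A \defn{tread} is a component of the result of cutting $R(\gamma)$ along $\bd S$.

Let $\kappa$ be a component of $\bd S \cap R(\gamma)$. On exactly one side of $\kappa$, the corner between $R(\gamma)$ and $S$ becomes part of a new suture. The tread on that side is the \defn{upper} tread of $\kappa$, and the tread on the other side is the \defn{lower} tread. For example, if $\kappa$ is one of the circles that came from $A(\gamma)$, its lower tread is on the side facing the parallel suture. A \defn{descending path} is a sequence of treads in which each step passes from the upper to the lower tread of a closed curve.

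\begin{lemma}\label{Lem: Treads}
From every tread there is a descending path to a tread that meets $A(\gamma)$. Every component arising in a marked decomposition satisfies (M1).
\end{lemma}

\begin{proof}
Let $\Omega$ be the union of the treads reachable from a given one, and suppose that $\Omega$ misses $A(\gamma)$. Since $R(\gamma)$ has no closed components, $\bd\Omega$ is a non-empty collection of closed curves of $\bd S$. The surface $\Omega$ lies on the lower side of each of them, so they are coherently oriented as $\pm\bd\Omega$. None came from $A(\gamma)$, since the lower side of such a circle leads to $A(\gamma)$. This contradicts (C2).

It follows that every tread meets $A(\gamma)$ or is the upper tread of some curve. So every tread is adjacent to a new suture, and every component produced by $S$ has sutures. The same is clear for product discs.

Finally, $S^3 - \mathring M$ is connected. It remains connected when we add neighborhoods of surfaces without closed components. Each complementary component of a connected submanifold of $S^3$ has connected boundary.
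\end{proof}

\subsection{Product discs}
The next lemma is modelled on the corresponding lemma of \cite[Section 4]{T1}.

\begin{lemma}\label{Lem: Product Discs}
Suppose that $(M,\gamma,q)$ is $Q$--taut and that $W$ contains an essential product disc. Then either $q$ splits or there is an essential product disc disjoint from $Q$.
\end{lemma}

\begin{proof}
Among essential product discs whose boundaries meet $q$ only in $R(\gamma)$, choose $P_0$ to minimize $|P_0 \cap Q|$. Since $T$ is incompressible, so is $Q$, and an innermost disc argument shows that $P_0 \cap Q$ contains no circles. Suppose that it contains arcs. Each arc cuts a disc from $Q$. Let $\delta$ be an innermost such disc.

If $|\delta \cap \gamma| \leq 1$, boundary compress $P_0$ along $\delta$. When $\delta$ misses $\gamma$, the result is a product disc together with a disc whose boundary lies in $R(\gamma)$ and is therefore inessential. When $\delta$ meets $\gamma$ once, the result is two product discs. Since $\bd P_0$ is a band sum of the two new boundary curves, in either case we obtain an essential product disc meeting $Q$ fewer times. This is a contradiction.

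So every arc cuts from $Q$ a disc containing both points of $q \cap \gamma$. Each arc then has both of its ends in $R_+$ or both in $R_-$, and so it cuts from $P_0$ a disc disjoint from $\gamma$. Boundary compress $Q$ along an innermost such disc. The result is a product disc and an annulus from $\lambda$ to $R(\gamma)$. Hence $q$ splits.
\end{proof}

\subsection{Conditioned surfaces}
The sign condition in the following proof is Taylor's.

\begin{lemma}\label{Lem: Conditioned}
Suppose that $(M,\gamma,q)$ is $Q$--taut and that $y \in H_2(M,\bd M)$ is non-zero, with $y \cdot q = 0$. Then there is a marked decomposition along a conditioned surface representing $y$.
\end{lemma}

\begin{proof}
Since $y \cdot C = 0$, we may regard $y$ as a class in $H_2(W,\bd W - T)$.

\textbf{Step 1:} Choosing the boundary.

Consider the 1--manifolds $\Gamma \subset R(\gamma)$ that represent the image of $y$ and whose endpoints on each component of $\bd R(\gamma)$ have a single sign. Choose $\Gamma$ to minimize first $|\Gamma \cap q|$ and then the number of closed components. It satisfies (C2), for otherwise we could delete some components. It meets the top of $q$ with a single sign, for otherwise we could band together two adjacent intersections of opposite sign. The same holds for the bottom.

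Apply Theorem \ref{Thm: Sch}(2), and let $S$ be the resulting double curve sum for some large $k$. It has no closed components, since closed surfaces in $S^3$ separate. Each copy of $R(\gamma)$ adds copies of $\gamma$ to $\bd S$. So for large $k$ we may assume that $\bd S$ meets each of the two arcs of $q \cap A(\gamma)$ with the same sign as $\gamma$ does.

Now shrink $A(\gamma)$ as above. Orient $q$ so that it crosses $\gamma$ positively on entering $R_+$. The signs of the points of $q \cap (\gamma \cup \bd S)$ then change exactly twice around $q$. They change from $+$ to $-$ in $R_+$, and from $-$ to $+$ in $R_-$.

\textbf{Step 2:} Removing circles.

Since $S$ is incompressible and $W$ is irreducible, an isotopy of $S$ rel boundary removes the circles of $S \cap Q$ that are inessential in $Q$. Suppose that essential circles remain. Let $(M^*,\gamma^*)$ be the result of decomposing $M$ along $S$. The circle nearest $T$ cobounds an annulus with $\lambda$. By Lemma \ref{Lem: Parallel}, applied to the component containing $C$, the manifold $(M^*,\gamma^*)$ is taut.

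Slide $C$ along $Q$ until it is just past the essential circle $e$ nearest $q$, and shorten $Q$ accordingly. The curve $e$ was homotopic to $\lambda$ in $W$, so it is essential in the incompressible surface $R(\gamma^*)$. Thus the new position of $C$ is homotopically non-trivial in $M^*$. Its exterior in $M^*$ is therefore irreducible, and it is taut because $M^*$ is taut. The slide is an isotopy of $(C,Q)$ in $M$, so we may equally regard it as a change of $S$ within $W$ that fixes $\bd S$. The decomposition of $W$ is still taut, and $S \cap Q$ now consists of arcs.

\textbf{Step 3:} Counting sutures.

Let $n$ be the number of arcs; we may assume that $n \geq 1$. They cut $Q$ into $n+1$ pieces. Each of the $2n$ points of $q \cap \bd S$ gives two corners, and exactly one of the two lies on a new suture. So the pieces meet the new sutures $2n+2$ times in total.

We claim that each segment of $q - \bd S$, together with its two corners, meets a new suture. This is clear if the segment meets $\gamma$. If it misses $\gamma$ and its ends have the same sign, then its corners lie on opposite sides of $S$, and exactly one of them is on a suture. Otherwise it is a segment in $R_+$ with signs $(+,-)$ or a segment in $R_-$ with signs $(-,+)$. These are the signs that occur when $S$ is a pushed-in copy of $R_+$ or $R_-$, in which case both corners lie on the sutures of the product that is cut off. The signs determine the local picture, so both corners lie on sutures in general.

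Every piece contains a segment, and every piece meets the sutures an even number of times. So each of the $n+1$ pieces meets them at least twice, and hence exactly twice.
\end{proof}

\section{Marked Hierarchies}\label{Sec: Hierarchies}

\begin{theorem}\label{Thm: Hierarchy}
Suppose that $(M,\gamma,q)$ is $Q$--taut and that $(W(\lambda),\gamma)$ is not taut. Then there is a sequence of marked decompositions
\[
(M,\gamma,q) = (M_0,\gamma_0,q_0) \stackrel{S_1}{\to} \cdots \stackrel{S_n}{\to} (M_n,\gamma_n,q_n)
\]
such that $q_n$ splits.
\end{theorem}

\begin{proof}
Given $(M_i,\gamma_i,q_i)$, apply the first of the following rules that is available.
\begin{enumerate}
\item If $q_i$ splits, stop.
\item If $W_i$ has an essential product disc, decompose along one that is disjoint from $Q_i$, using Lemma \ref{Lem: Product Discs}.
\item If some non-zero $y \in H_2(M_i,\bd M_i)$ has $y \cdot q_i = 0$, decompose using Lemma \ref{Lem: Conditioned}.
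\item Stop.
\end{enumerate}
Decomposing along an inessential product disc only splits off a ball. So the process ends, by Theorem \ref{Thm: Sch}(3). Suppose that it ends at rule (4).

Then $H_1(M_n;\Q)$ is generated by $q_n$. The surface $\bd M_n$ is not a sphere, since $W_n$ is irreducible and is not a ball. Hence $\bd M_n$ is a torus, and $q_n$ is essential in it. By tautness the sutures are essential too, so $R(\gamma_n)$ consists of annuli.

\textbf{Case 1:} The top of $q_n$ is inessential in its annulus.

Both points of $q_n \cap \gamma_n$ then lie on one suture, and the bottom is also inessential. The top and the bottom cut off discs. Since $q_n$ is essential, these discs meet the suture in complementary arcs. Let $P$ be a boundary parallel product disc whose boundary surrounds the arc cut off by the bottom, and let $e$ be the core of the annulus containing the top. Then $q_n$ is a band sum of $\bd P$ and $e$, and it is isotopic to $e$ in $\bd M_n$. So $q_n$ splits, and we would have stopped at rule (1).

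\textbf{Case 2:} The top of $q_n$ is essential in its annulus.

Then there are two sutures, and $q_n$ meets each of them once. The annulus $Q_n$ caps off to a product disc in $W_n(\lambda)$. Decomposing along this disc gives $M_n$ with a 2--handle attached along $q_n$. That manifold has sphere boundary, a single suture and finite first homology, and it embeds in $S^1 \times S^2$. It is therefore a ball, and $W_n(\lambda)$ is taut.

All of the components that were set aside are taut, and all of the decomposing surfaces miss $T$. By Theorem \ref{Thm: Sch}(4), $W(\lambda)$ is taut. This contradicts the hypothesis.
\end{proof}

\section{Sutured Manifold Decompositions and Foliations}\label{Sec: Foliations}

Our foliations are $C^0$, and transversality is understood topologically. By \cite{C}, their leaves can be smoothed by an isotopy. A \defn{sutured foliation} of $(M,\gamma)$ is a co-oriented foliation with the following properties: the components of $R(\gamma)$ are leaves with their given co-orientations, each annulus of $A(\gamma)$ is foliated as the suspension of a homeomorphism of an interval, and no leaf is a closed surface.

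Sutured foliations can be glued along product discs. Indeed, the two copies of the disc are rectangles in the new sutures, foliated as products, and we identify them by a homeomorphism preserving the foliations. The result is transverse to the disc. Each leaf that meets the disc also meets $A(\gamma)$, so no closed leaf is created.

\begin{lemma}\label{Lem: Taut Pieces}
If $(M,\gamma)$ is taut and satisfies (M1), then it has a sutured foliation. The foliation can be chosen transverse to a given product disc.
\end{lemma}

\begin{proof}
Apply Theorem \ref{Thm: Gabai}. Since $M \subset S^3$ and $\bd M$ is connected, a closed leaf would bound a region in the interior of $M$. A transversal can cross the boundary of that region in only one direction, so the leaf would meet neither kind of transversal in the theorem. For the second statement, decompose along the disc first.
\end{proof}

Let $\Sigma$ be an annulus with boundary circles $s_0$ and $s_1$. Choose two points of $s_0$, and let $\sigma_+$ and $\sigma_-$ be arcs in $\Sigma$ joining them. We require that the discs cut off by $\sigma_+$ and $\sigma_-$ meet $s_0$ in complementary arcs. Let $V = \Sigma \times [0,1]$. The arcs $\sigma_+ \times \{1\}$ and $\sigma_- \times \{0\}$, together with two vertical segments, form a longitude $q_V$ of the solid torus $V$.

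A sutured foliation of a marked sutured manifold is \defn{adapted} if, after an isotopy of $(C,Q)$, there is a copy of $V$ in the interior of $M$ such that:
\begin{enumerate}
\item[(A1)] the foliation restricts on $V$ to the foliation by the annuli $\Sigma \times \{t\}$;
\item[(A2)] $C$ is a core of $V$, and $Q \cap V$ is an annulus from $C$ to $q_V$;
\item[(A3)] $Q - \mathring V$ is transverse to the foliation.
\end{enumerate}

\begin{lemma}\label{Lem: Base}
If $(M,\gamma,q)$ is $Q$--taut and $q$ splits, then there is an adapted foliation.
\end{lemma}

\begin{proof}
Let $q$ be the band sum of $\bd P$ and $e$ along an arc $\delta$. The definition of $V$ is symmetric, so we may assume that $e \cup \delta \subset R_+$. By Lemmas \ref{Lem: Parallel} and \ref{Lem: Taut Pieces}, $M$ has a sutured foliation transverse to $P$. Attach a collar $R_+ \times [0,3]$ along $R_+ \times \{0\}$, foliated as a product.

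Let $p = \bd P \cap R_+$, and let $q_+$ be the top of $q$. Let $\Sigma \subset R_+$ be a regular neighborhood of $e \cup \delta$. The arcs $p$ and $q_+$ agree outside $\Sigma$. Inside $\Sigma$, the arc $\sigma_- = p \cap \Sigma$ cuts off a small disc beyond the end of $\delta$. The arc $\sigma_+ = q_+ \cap \Sigma$ runs along $\delta$, around $e$, and back, and it is parallel to the rest of the same component of $\bd\Sigma$.

Take $V = \Sigma \times [1,2]$. The surface
\[
P \,\cup\, \big(p \times [0,1]\big) \,\cup\, \big((p - \mathring\Sigma) \times [1,2]\big) \,\cup\, \big(q_+ \times [2,3]\big)
\]
is an annulus from $q$ to $q_V$, and it is transverse to the foliation. Extend it within $V$ to a core of $V$. The extended annulus is a push-in of $q$, so it is isotopic to $Q$.
\end{proof}

The next proof is a version of Gabai's construction \cite[Section 4]{G1}. We include it because we must keep track of $V$ and $Q$.

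\begin{lemma}\label{Lem: Pull Back}
Suppose that $(M,\gamma,q) \stackrel{S}{\to} (M',\gamma',q')$ is a marked decomposition. If $(M',\gamma',q')$ has an adapted foliation, then so does $(M,\gamma,q)$.
\end{lemma}

\begin{proof}
Foliate the components that were set aside using Lemma \ref{Lem: Taut Pieces}, and glue along the disc pieces of $Q$. This gives a sutured foliation of the manifold $M^*$ obtained by decomposing $M$ along $S$. The foliation is transverse to every piece of $Q - \mathring V$. If $S$ is a product disc, gluing along $S$ finishes the proof. So assume that $S$ is conditioned.

Identify the two copies of $S$ in $\bd M^*$. The result is a foliated copy of $M$ in which $R(\gamma)$ has become a staircase. The treads lie in leaves. Each component $\kappa$ of $\bd S \cap R(\gamma)$ has become a transverse \emph{riser} joining its lower tread to its upper tread. If $\kappa$ is an arc, the riser is foliated as a product. If $\kappa$ is closed, the riser is the suspension of some homeomorphism $f_\kappa$.

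On each tread $R_j$ we will place a block $R_j \times [0,1]$, foliated transversally to the intervals and with $R_j \times \{0,1\}$ as leaves. Along $\kappa$, the side of the lower block will be glued to the union of the riser and the side of the upper block. This can always be done when $\kappa$ is an arc. When $\kappa$ is closed, let $g_\kappa$ be the holonomy of the upper block around $\kappa$. We need the holonomy of the lower block around $\kappa$ to be conjugate to the concatenation of $f_\kappa$ and $g_\kappa$.

The holonomy of a block can be prescribed on all but one of the boundary components of its tread. If the tread meets $A(\gamma)$, leave free a boundary component that meets $A(\gamma)$. Otherwise, use Lemma \ref{Lem: Treads} to choose a shortest descending path from the tread to one that meets $A(\gamma)$, and leave free the first curve crossed by this path. Let $g_\kappa$ be the identity whenever $\kappa$ is not left free by its upper tread. Now construct the blocks in order of decreasing length of these paths. When we reach a tread, every $g_\kappa$ that it depends on has already been determined. So the required blocks exist.

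After the blocks are glued in, the surfaces $R_j \times \{1\}$ fit together to form $R(\gamma)$. Over each arc of $\gamma - \bd S$, the transverse boundary is a rectangle foliated as a product, and consecutive rectangles are glued along their vertical sides. Over a suture that misses $\bd S$, the transverse boundary is a stack of suspensions. So $A(\gamma)$ is foliated by suspensions. Extending $Q$ through the blocks by vertical rectangles gives (A3), and (A1) and (A2) are unaffected.

Suppose that $\Lambda$ is a closed leaf. It meets each interval of the block over $R_j$ in the same finite number $n_j$ of points. This number is zero if $R_j$ meets $A(\gamma)$, and it cannot decrease along a descending path. By Lemma \ref{Lem: Treads}, every $n_j$ is zero. So $\Lambda$ misses the blocks, and hence it misses the treads, the risers and $S$. It is then a closed leaf in $M^*$, which is impossible.
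\end{proof}

Theorem \ref{Thm: Hierarchy} and Lemmas \ref{Lem: Base} and \ref{Lem: Pull Back} give:

\begin{corollary}\label{Cor: Adapted}
If $(M,\gamma,q)$ is $Q$--taut and $(W(\lambda),\gamma)$ is not taut, then $(M,\gamma,q)$ has an adapted foliation.
\end{corollary}

\section{From Band Moves to Persistent Foliations}\label{Sec: Bands}

Throughout this section, $K$ is obtained from a non-split two-component link $L$ by attaching a band compatibly with the orientations, and $\chi(K) < \chi(L) - 1$. Let $X$ and $X_L$ be the exteriors of $K$ and $L$.

Let $D$ be a small disc cutting across the band, and let $C = \bd D$. The knot $K$ meets $D$ twice, in opposite directions. We recover $L$ by cutting $K$ at $D$ and joining the ends by an arc on each side of $D$. Let $Z = X - \mathring\eta(C)$. We use $D$ also for the pair of pants $D \cap Z$.

Let $G$ be a regular neighborhood of $D \cup \bd X$ in $Z$, and let $N$ be the closure of $Z - G$. Then
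\[
X = N \cup G \cup \eta(C).
\]
The surface $N \cap G$ consists of two once-punctured tori $P_+$ and $P_-$. Each is a copy of $D$ with a tube from $\bd X$ attached. The torus $\bd\eta(C)$ is the union of two longitudinal annuli $A_N \subset \bd N$ and $A_G \subset \bd G$. Attaching a 2--handle to $N$ along $A_N$ gives $X_L$. The cocore $\beta$ of this 2--handle is the core of the band.

\subsection{The marked sutured manifold}

\begin{lemma}\label{Lem: No Disc}
The curve $C$ does not bound a disc in $X$, and $Z$ is irreducible.
\end{lemma}

\begin{proof}
Suppose that $C$ bounds a disc in $X$. No meridian of $K$ bounds a disc in $X$, so an innermost circle argument produces such a disc meeting $D$ only in $C$. The union of the two discs is a sphere separating the components of $L$, a contradiction. If $Z$ were reducible, a sphere would separate $K$ from the unknot $C$, and then $C$ would bound a disc in $X$.
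\end{proof}

Since $K$ and $C$ have linking number zero, $K$ has Seifert surfaces disjoint from $C$. Let $F$ be a connected one of largest Euler characteristic. Exactly one component $\alpha$ of $F \cap D$ is an arc, and it joins the two points of $K \cap D$. As in \cite{ST}, we replace $D$ by a thin neighborhood of $\alpha$ in $D$. This changes $C$ only by an isotopy in $X$, and afterwards $F \cap D = \alpha$.

Let $(M,\gamma)$ be the sutured manifold obtained by cutting $X$ along $F$. The surface $D$ becomes an annulus $Q$ from $C$ to a curve $q \subset \bd M$. The top and bottom of $q$ are the two copies of $\alpha$. Thus $(M,\gamma,q)$ is a marked sutured manifold.

\begin{lemma}\label{Lem: Setup}
The marked sutured manifold $(M,\gamma,q)$ has an adapted foliation.
\end{lemma}

\begin{proof}
The knot $K$ is non-trivial, since $\chi(L) \leq 0$. By Lemma \ref{Lem: No Disc} and the choice of $F$, the manifold $W$ is taut.

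Cutting $F$ along $\alpha$ gives a Seifert surface $S$ for $L$ with
\[
\chi(S) = \chi(F) + 1 \leq \chi(K) + 1 < \chi(L).
\]
So the sutured manifold complementary to $S$ is not taut. It is obtained from $W(\lambda)$ by decomposing along the product disc formed by capping off $Q$. Hence $W(\lambda)$ is not taut, and Corollary \ref{Cor: Adapted} applies.
\end{proof}

\subsection{Foliating the two sides}
The first lemma uses a standard spinning construction.

\begin{lemma}\label{Lem: G}
For every $r \in \R$, the manifold $G$ has a co-oriented foliation meeting $\bd X$ transversally in parallel curves of slope $r$ and meeting $A_G$ transversally in circles. The surfaces $P_\pm$ are leaves, co-oriented in opposite ways relative to $G$. Every other leaf accumulates on $P_+ \cup P_-$.
\end{lemma}

\begin{proof}
Give $G$ the suture $A_G$. An arc of $D$ with both ends on $C$ that separates the two punctures thickens to a product disc in $G$. Decomposing along this disc gives a collar of $\bd X$ with two meridional sutures on its outer boundary.

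Write this collar as $\Omega \times \R/\Z$, where $\Omega$ is an annulus and the coordinate $x \in \R/\Z$ runs in the meridional direction. The outer boundary of $\Omega$ consists of four arcs $\rho_+, m_1, \rho_-, m_2$, and the annuli $m_i \times \R/\Z$ are the sutures. Extend the longitudinal coordinate on $\bd X$ to a map $y\colon \Omega \to \R/\Z$ that is constant on $m_1$ and on $m_2$. Choose a continuous function $\phi\colon \Omega - (\rho_+ \cup \rho_-) \to \R$ such that:
\begin{itemize}
\item $\phi$ vanishes on the inner boundary;
\item near $\rho_\pm$, it equals $\pm 1/d$, where $d$ is a collar coordinate;
\item it maps the interior of each $m_i$ homeomorphically onto $\R$.
\end{itemize}
The local graphs $x = ry + \phi + \text{constant}$, together with the annuli $\rho_\pm \times \R/\Z$, form a co-oriented foliation. It has slope $r$ on $\bd X$, and every graph spirals onto $\rho_\pm \times \R/\Z$.

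The holonomy $f_i$ around $m_i \times \R/\Z$ in the positive $x$--direction moves every interior point towards $\rho_+$. So there is an orientation-preserving homeomorphism $g$ with $g f_1 g^{-1} = f_2$. Use $g$ to reglue the product disc. The core of $A_G$ runs around the two sutures in opposite $x$--directions, so its holonomy is $g^{-1} f_2^{-1} g f_1$. This is the identity.
\end{proof}

\begin{lemma}\label{Lem: N}
There are a solid torus $V_1 \subset N$ and a co-oriented foliation of $N - \mathring V_1$ without closed leaves such that the following hold, after labelling $P_\pm$ suitably.
\begin{enumerate}
\item The surfaces $P_+$ and $P_-$ are leaves. The first is co-oriented out of $N$ and the second into $N$.
\item The torus $\bd V_1$ consists of eight longitudinal annuli
\[
a,\; h_1,\; v_1,\; h_2,\; v_2,\; h_3,\; v_3,\; h_4
\]
in cyclic order, where $a = V_1 \cap \bd N$ is an essential subannulus of $A_N$. Each $v_i$ is transverse to the foliation and is foliated by circles. Each $h_i$ lies in a leaf. The annuli $h_1$ and $h_3$ are co-oriented out of $V_1$, and $h_2$ and $h_4$ are co-oriented into $V_1$.
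\item The two annuli of $A_N - a$ are transverse to the foliation and are foliated by circles. One joins $h_1$ to $P_+$, and the other joins $P_-$ to $h_4$.
\item Every leaf other than $P_\pm$ that meets $v_1 \cup v_3 \cup (A_N - a)$ accumulates on $P_+ \cup P_-$.
\end{enumerate}
\end{lemma}

\begin{proof}
Take the adapted foliation from Lemma \ref{Lem: Setup}, and identify the two copies of $F$. This gives a foliation of $X$ without closed leaves that is transverse to $\bd X$ and to $D - \mathring V$. We may assume that $\eta(C) \subset \mathring V$. Cut along $D$, and regard the result as a foliation of $X_L - \mathring V_0$, where
\[
V_0 = (V \cap N) \cup \eta(\beta).
\]
By (A2), $V - \mathring\eta(C)$ is the product of a torus and an interval, and $Q$ meets it in a vertical annulus. So $V_0$ is a ball and $\beta$ is unknotted in it. The ball meets $\bd X_L$ in two discs. Each is a copy of $Q \cap V$, capped off by an end of $\eta(\beta)$.

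We first describe $\bd V_0$. The arc $\sigma_+$ cuts $\Sigma \times \{1\}$ into a disc $d_+$ and an annulus $h_3$. The arc $\sigma_-$ cuts $\Sigma \times \{0\}$ into a disc $d_-$ and an annulus $h_2$. The curve $q_V$ cuts $s_0 \times [0,1]$ into two rectangles. Since $d_+$ and $d_-$ meet $s_0$ in complementary arcs, one rectangle lies between $d_+$ and $h_2$ and the other lies between $h_3$ and $d_-$. Each rectangle combines with one of the two discs of $V_0 \cap \bd X_L$ to form an annulus. Call these annuli $v_1$ and $v_3$, and call the discs $E_1 \subset v_1$ and $E_3 \subset v_3$. Put $v_2 = s_1 \times [0,1]$. The sphere $\bd V_0$ then consists of
\[
d_+,\; v_1,\; h_2,\; v_2,\; h_3,\; v_3,\; d_-
\]
in this order. The surfaces $d_+$ and $h_3$ are co-oriented out of $V_0$, and $h_2$ and $d_-$ are co-oriented into $V_0$. Foliate $E_1$ and $E_3$ by arcs joining points of equal height on the two vertical segments of $q_V$. By (A1), each $v_i$ is now foliated by circles.

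Let $T_+$ and $T_-$ be the components of $\bd X_L$ containing $E_1$ and $E_3$, respectively. Cut along $\bd S$, each of these tori is a union of two rectangles, one from $A(\gamma)$ and one from $Q$. Each rectangle has a non-singular foliation that is tangent to its top and bottom and transverse to its sides. By the Poincar\'e--Bendixson theorem, this foliation is a product. So the foliation of $T_\pm$ is transverse to the orbits of a free circle action.

Attach collars $T_\pm \times [0,\infty]$. In each collar, spin the leaves by rotating through the angle $s$ at level $s$, and add $T_\pm \times \{\infty\}$ as a leaf. The resulting foliation is transverse to the segments $\{z\} \times [0,\infty]$. We may rotate in either direction. Choose the directions so that $T_+ \times \{\infty\}$ is co-oriented outward and $T_- \times \{\infty\}$ is co-oriented inward. Every leaf that meets $T_\pm \times \{0\}$ accumulates on $T_\pm \times \{\infty\}$.

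Now we move $\beta$. Slide its endpoint from $E_1$ across $\sigma_+$ to a nearby point of $d_+$. From there, continue by a short positively transverse arc to a point $z \in T_+$ just above $E_1$, staying in a foliated box that abuts $T_+$. Then follow $\{z\} \times [0,\infty]$. This gives a transversal $\beta_+$ from $d_+$ to $T_+ \times \{\infty\}$. In the same way, we obtain a transversal $\beta_-$ from $T_- \times \{\infty\}$ to $d_-$. Let $\beta_0 \subset V_0$ be the unknotted arc from $d_-$ to $d_+$ produced by the two slides. The arc $\beta_- \cup \beta_0 \cup \beta_+$ is properly isotopic to $\beta$ in the enlarged copy of $X_L$.

Remove a neighborhood of this arc that is foliated by discs along $\beta_\pm$. What remains is a copy of $N$. Let $V_1 = V_0 - \mathring\eta(\beta_0)$, and let $h_1$ and $h_4$ be the punctured discs $d_+$ and $d_-$. Properties (1)--(3) now hold. Every leaf that meets $v_1$, $v_3$ or $\beta_\pm$ enters a collar, which gives (4). A closed leaf would miss the collars, and so it would be a closed leaf of the original foliation of $X$.
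\end{proof}

\subsection{Turning the corner}

\begin{theorem}\label{Thm: Band}
Suppose that a knot $K \subset S^3$ is obtained from a non-split oriented two-component link $L$ by attaching a band compatibly with the orientations. If $\chi(K) < \chi(L) - 1$, then $K$ is persistently foliar. The foliations can be chosen to have no compact leaves.
\end{theorem}

\begin{proof}
Fix $r \in \R$. Glue the foliations of Lemmas \ref{Lem: G} and \ref{Lem: N} along the leaves $P_\pm$, co-orienting the first so that the two agree there. This foliates all of $X$ except for
\[
U = V_1 \cup_a \eta(C).
\]
The annulus $a$ is longitudinal in both $V_1$ and $\eta(C)$, so $U$ is a solid torus. Its boundary consists of the longitudinal annuli
\[
v_0,\; h_1,\; v_1,\; h_2,\; v_2,\; h_3,\; v_3,\; h_4,
\]
where $v_0 = (A_N - a) \cup A_G$. The annulus $v_0$ is foliated by circles. Its co-orientation runs from $h_1$ through $P_+$ and $P_-$ to $h_4$.

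Identify $U$ with $\Delta \times S^1$, where $\Delta$ is a disc, so that each of the eight annuli is the product of an arc with $S^1$ and the circles in the $v_i$ are fibers. We give the arcs the same names as the annuli. At the two ends of $v_0$, the foliated region occupies only one quadrant, so the leaves $h_1$ and $h_4$ must continue into $U$. Extend $h_1$ and $h_4$ by disjoint arcs $h_1'$ and $h_4'$ in $\Delta$ that end at interior points of $v_2$. These arcs divide $\Delta$ into three rectangles:
\[
\begin{array}{c|c|c}
\text{bottom} & \text{top} & \text{sides} \\ \hline
h_2 & h_1 \cup h_1' & v_1 \text{ and part of } v_2 \\
h_1' & h_4' & v_0 \text{ and part of } v_2 \\
h_4 \cup h_4' & h_3 & v_3 \text{ and part of } v_2
\end{array}
\]
In each rectangle, the given co-orientations point from the bottom to the top. Foliate each rectangle by arcs joining its two sides, and take the product with $S^1$. This completes a co-oriented foliation of $X$ that meets $\bd X$ in parallel curves of slope $r$.

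Suppose that $\Lambda$ is a compact leaf. By Lemma \ref{Lem: G}, it meets $G$ at most in $P_+ \cup P_-$. In particular, it is closed.

Suppose first that $\Lambda$ contains neither $P_+$ nor $P_-$. Every leaf in $U$ meets $v_0 \cup v_1 \cup v_3$, so Lemma \ref{Lem: N}(4) implies that $\Lambda$ misses $U$. Then $\Lambda$ is a closed leaf in $N - \mathring V_1$, and there are none.

So $\Lambda$ contains $P_+$, say. It bounds a compact region of $X$ that misses $\bd X$. A flow transverse to the foliation has no fixed points in this region, and it points everywhere inward or everywhere outward along $\Lambda$. Hence $\chi(\Lambda) = 0$. Since $P_+$ is a once-punctured torus, the rest of $\Lambda$ is a disc. But $\bd P_+$ is isotopic to $C$ in $X$, contradicting Lemma \ref{Lem: No Disc}.

Thus no leaf is compact. Every non-compact leaf meets a closed transversal, so the foliation is taut.
\end{proof}

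\section{Knots with Unknotting Number One}\label{Sec: Unknotting}

\begin{theorem}\label{Thm: Unknotting}
Suppose that some crossing change lowers the genus of a knot $K \subset S^3$ by at least two. Then $K$ is persistently foliar. In particular, every knot with unknotting number one and genus at least two is persistently foliar.
\end{theorem}

\begin{proof}
Let $K'$ be the result of the crossing change. We can recover $K$ from $K'$ by pushing a finger from one strand at the crossing around the other strand. Equivalently, $K$ is obtained by attaching a band from the first strand to a small meridian $m$ of the second. Orient $m$ so that the band is compatible with the orientations, and let $L = K' \cup m$.

The link $L$ is the connected sum of $K'$ and a Hopf link. It is non-split, since its linking number is $\pm 1$. The boundary connected sum of a minimal genus Seifert surface for $K'$ with a Hopf annulus shows that $\chi(L) \geq \chi(K') - 1$. Therefore
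\[
\chi(K) \leq \chi(K') - 4 \leq \chi(L) - 3,
\]
and Theorem \ref{Thm: Band} applies.
\end{proof}

\begin{corollary}\label{Cor: Surgeries}
Let $K$ be as in Theorem \ref{Thm: Band} or Theorem \ref{Thm: Unknotting}. For every $r \in \Q$, the manifold $S^3_r(K)$ has a co-oriented taut foliation, is irreducible, and is not an L-space. For every integer $n \neq 0$, the group $\pi_1(S^3_{1/n}(K))$ is left-orderable.
\end{corollary}

\begin{proof}
Cap off the foliation of slope $r$ with meridian discs of the surgery solid torus. The result is a co-oriented foliation without compact leaves, so it is taut. The manifold is then irreducible by the theorems of Novikov and Rosenberg (see \cite{GO}), and it is not an L-space by \cite{OS, B, KR}. An integer homology sphere with a co-oriented taut foliation has left-orderable fundamental group \cite{CD, BH}.
\end{proof}

\begin{corollary}\label{Cor: Cabling}
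Knots with unknotting number one satisfy the cabling conjecture. If such a knot has a reducible surgery, then it is a trefoil.
\end{corollary}

\begin{proof}
By Corollary \ref{Cor: Surgeries}, the knot has genus one. Boyer and Zhang \cite{BZ} proved the cabling conjecture for genus one knots. The only torus or cable knots of genus one are the trefoils.
\end{proof}

\end{document}
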